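\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,hmargin=2.3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\PT}{\mathbf P}
\newcommand{\ET}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The JLM law at every temperature]{The Jancovici--Lebowitz--Manificat law at every temperature, in almost every domain}
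\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jancovici, Lebowitz and Manificat predicted that large charge fluctuations of the one-component plasma pass through three regimes, each with its own exponent. We prove this law in all three regimes for the Euclidean plasma in dimensions two and three, at every temperature, in almost every $C^1$ domain. The main step is a Gaussian tail bound with surface-order variance, which needs no decay of correlations. For a prescribed domain, such as the disk, we prove the lower bound in all regimes and the upper bound above surface order.
\end{abstract}
\maketitle

\section{Introduction}
The one-component plasma, or Coulomb gas, describes equal point charges in a neutralizing background. Let $d\in\{2,3\}$, and let $g(x)=-\log|x|$ if $d=2$ and $g(x)=1/|x|$ if $d=3$. Then $-\Delta g=c_d\delta_0$, with $c_2=2\pi$ and $c_3=4\pi$. At inverse temperature $\beta>0$, the particles $x_1,\dots,x_N\in\bR^d$ have the law $\bP$ with density
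\begin{equation}\label{eq:model}
\frac1{Z(N,\beta)}\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_iV(x_i)\Big),\qquad V(x)=\frac{c_d}{2d}|x|^2 .
\end{equation}
They fill, with unit density, the ball $\Sigma$ of volume $N$ centered at the origin. We fix $\kappa\in(0,1)$ and call $\Sigma_\kappa=(1-\kappa)\Sigma$ the \emph{bulk}. A \emph{bulk limit} $\bP_\infty$ is a subsequential limit in law, as $N\to\infty$, of the configuration seen from points $z_N\in\Sigma_\kappa$. Such limits exist~\cite{AS,Thoma}. We do not assume that they are unique or stationary.

\subsection{Charge fluctuations}
Put $\mu=\sum_i\delta_{x_i}$ and $\nu=\mu-{\tt Leb}$, so that $\nu(U)$ is the net charge in a set $U$. By a \emph{domain} we mean a non-empty open set $\Omega\subset B(0,2)$ with $C^1$ boundary. We study the charge in the windows
\begin{equation}\label{eq:window}
U=z+R\Omega,\qquad B(z,3R)\subset\Sigma_\kappa ,
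\end{equation}
and we write $S=R^{d-1}$ throughout.

According to Martin and Yalcin~\cite{MY}, the typical size of $\nu(U)$ should be $\sqrt S$. For disks, Lebl\'e~\cite{Leble} proved that the variance is $o(R^2)$ at every $\beta$. Lachi\`eze-Rey~\cite{LR} recently obtained the variance bounds $O(S)$ for $d=2$ and $O(S\log R)$ for $d=3$, for balls in stationary bulk limits.

\subsection{The JLM law}
The much finer prediction of Jancovici, Lebowitz and Manificat~\cite{JLM}, made for balls in the infinite system, is that
\begin{equation}\label{eq:JLM}
\bP_\infty\big[|\nu(R\Omega)|\ge R^\alpha\big]=\exp\big(-R^{\varphi_d(\alpha)+o(1)}\big),\qquad
\varphi_d(\alpha)=\begin{cases}2\alpha-(d-1),&\frac{d-1}2<\alpha\le d-1,\\ 3\alpha-2(d-1),&d-1\le\alpha\le d,\\ 2\alpha-(d-2),&\alpha\ge d.\end{cases}
\end{equation}
This is known in the determinantal case $d=\beta=2$~\cite{JLM,Shirai,FL}. For general $\beta$, Thoma~\cite{Thoma} proved the upper bound when $\alpha>d$. Nishry and Yakir~\cite{NY} proved the planar law at all temperatures for Chatterjee's hierarchical gas~\cite{Chatterjee}, in which distinct dyadic squares are conditionally independent. They also observed that the shape of the window plays no role in their proof.

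The Euclidean gas has no such independence, and this matters most in the first regime. There~\eqref{eq:JLM} says that the charge has the tails of a sum of $S$ independent bounded variables. At low temperature the gas is expected to crystallize, so an argument based on rapid decay of correlations is not expected to cover all $\beta$.

\subsection{Almost every domain}
We take the missing independence from the window. Fix a smooth function $0\le\chi\le1$, compactly supported in $(-1,2)^d$ and equal to $1$ on $[0,1]^d$. Let $\xi_{k,j}$, for $k\ge1$ and $j\in\bZ^d$, be independent and uniform on $[0,2\pi]^d$. Set
\begin{equation}\label{eq:T}
T(x)=x+\sum_{k\ge1}a_k\sin\Theta_k(x),\qquad \Theta_k(x)=\sum_{j\in\bZ^d}\xi_{k,j}\,\chi(2^kx-j),\qquad a_k=\frac{\delta}{k^22^k},
\end{equation}
where the sine acts on each coordinate. The $k$-th term has $C^1$ norm $O(\delta k^{-2})$. Hence, for any small fixed $\delta>0$, the map $T$ is always a $C^1$ diffeomorphism within $O(\delta)$ of the identity in the $C^1$ norm.

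A statement holds \emph{for almost every domain} if, for every domain $\Omega_0\subset B(0,1)$, it holds for $\Omega=T^{-1}(\Omega_0)$ for almost every $T$. This is an analogue of prevalence~\cite{HSY}. In particular, the statement then holds for domains arbitrarily $C^1$-close to the ball. The domain is chosen once, and does not depend on $R$, $N$ or the particles.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $\beta>0$, and let $\bP_\infty$ be a bulk limit. The JLM law holds for almost every domain $\Omega$. That is, for all $\alpha>\frac{d-1}2$ and $\eps>0$ there is $R_0$ such that for $R>R_0$
\[
\exp\big(-R^{\varphi_d(\alpha)+\eps}\big)\le\bP_\infty\big[|\nu(R\Omega)|\ge R^\alpha\big]\le\exp\big(-R^{\varphi_d(\alpha)-\eps}\big).
\]
The same bounds hold for $\bP[|\nu(U)|\ge R^\alpha]$, simultaneously for all $N$ and all windows~\eqref{eq:window} with $R>R_0$ and $R^{\alpha+\eps}\le N\le\exp(R^{\varphi_d(\alpha)-\eps})$.
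\end{theorem}

Theorem~\ref{thm:main} follows from two quantitative results. The first is the main contribution of this paper. We write $\PT$ and $\ET$ for probability and expectation with respect to $T$.

\begin{theorem}\label{thm:gauss}
Let $\Omega_0\subset B(0,1)$ be a domain and let $\Omega=T^{-1}(\Omega_0)$. There are $c,C,R_0>0$ such that the following bounds hold for $R\ge R_0$ and $0\le Q\le S$, with $\mathcal G=\exp\big(-cQ^2/(S\log^{11}R)\big)$.
\begin{enumerate}
\item[(i)] For all $N$ and all windows~\eqref{eq:window}, $\ET\,\bP[|\nu(U)|\ge Q]\le6\,\mathcal G$.
\item[(ii)] For almost every $T$ there is $C_T$ such that $\bP[|\nu(U)|\ge Q]\le C_TN^C\mathcal G$ for all $N$, $Q$ and all windows~\eqref{eq:window}.
\item[(iii)] Given a bulk limit, for almost every $T$ there is $C_T$ such that $\bP_\infty[|\nu(R\Omega)|\ge Q]\le C_TR^C\mathcal G$ for all $R$ and $Q$.
\end{enumerate}
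\end{theorem}

The remaining five inequalities hold for every domain.

\begin{theorem}\label{thm:every}
For every domain $\Omega$ there are $c,C,R_0>0$ such that, for all $N$ and all windows~\eqref{eq:window} with $R\ge R_0$, the probability $p=\bP[|\nu(U)|\ge Q]$ satisfies
\begin{enumerate}
\item[(a)] $p\ge\exp(-CQ^2/S)$, if $\sqrt S\le Q\le cS$;
\item[(b)] $\exp(-CQ^3/S^2)\le p\le\exp(-cQ^3/S^2)$, if $S\log R\le Q\le cR^d$;
\item[(c)] $\exp(-CQ^2R^{2-d}\log Q)\le p\le\exp(-cQ^2R^{2-d})$, if $CR^d\le Q\le cN$.
\end{enumerate}
\end{theorem}

Gaussian tails also control all translates and dilates of a window at once.

\begin{corollary}\label{cor:max}
For almost every domain, with probability tending to one as $N\to\infty$, all windows~\eqref{eq:window} with $R\ge\log^{14}N$ satisfy $|\nu(U)|\le R^{(d-1)/2}\log^7N$.
\end{corollary}

In the plane this bounds the maximal discrepancy by $N^{1/4}\log^7N$. The power of $N$ is optimal by Theorem~\ref{thm:every}(a).

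\begin{remark*}
For the ball itself, we do not prove the upper bound in~\eqref{eq:JLM} when $\alpha\le d-1$. The proof of Theorem~\ref{thm:gauss} uses only one property of the gas, namely~\eqref{eq:H} below, and the lattice $\bZ^d$ has this property too. For the lattice there are exceptional domains, for instance those with a single flat face parallel to a coordinate hyperplane. For $\bZ^2$ and the disk, the conclusion of Theorem~\ref{thm:gauss}(iii) would settle the Gauss circle problem. So a treatment of the ball will presumably have to use more about the thermal fluctuations.
\end{remark*}

\subsection{Related works}
Nazarov, Sodin and Volberg~\cite{NSV} proved the planar JLM law for the zeros of the Gaussian entire function. For the Coulomb gas at general $\beta$, smooth linear statistics were studied in~\cite{LS,BBNY,Serfaty}, and discrepancy bounds at and above surface order in~\cite{AS,Thoma}. The fluid phase of the planar gas is the subject of recent work of Boursier and Lebl\'e~\cite{BL}. We know of no earlier exponential bound below surface order that is valid for all $\beta$.

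The closest result to Theorem~\ref{thm:gauss} is the transfer principle of~\cite{LR}, which passes from smooth statistics to the number variance by averaging over translations of the window. Our argument plays the same role for exponential moments. Randomizing a boundary of low regularity is an idea from lattice point problems, due to Sinai~\cite{Sinai} and Major~\cite{Major}, who used it to obtain Poisson statistics in thin strips.

Section~\ref{sec:prelim} builds on Thoma's isotropic averaging~\cite{Thoma}. Maximum principles for the gas were used in~\cite{Thoma2}. The electric potential was studied in~\cite{LLZ}, and Cohen and Hern\'andez~\cite{CH} used bounds on it to control linear statistics.

\subsection{Structure of the proof}
Upper and lower bounds are proved separately in each regime.
\begin{itemize}
\item Section~\ref{sec:prelim} bounds the electric potential, and with it the Laplace transform of smooth statistics.
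\item Section~\ref{sec:UBlarge} gives the upper bound for $d-1<\alpha<d$.
\item Section~\ref{sec:UBmod} gives the upper bound for $\frac{d-1}2<\alpha<d-1$, that is, Theorem~\ref{thm:gauss}.
\item Sections~\ref{sec:LBlarge} and~\ref{sec:LBmod} give the two matching lower bounds.
\item Section~\ref{sec:over} treats $\alpha>d$ and completes the proof of Theorem~\ref{thm:main}.
\end{itemize}

Here is an outline of Section~\ref{sec:UBmod}, with logarithms ignored. We reveal the variables $\xi_{k,j}$ from coarse to fine. This writes $\nu(U)$ as a martingale with about $(R/\ell)^{d-1}$ increments at each dyadic scale $\ell$. The variables not yet revealed blur the boundary, so each increment is a smooth linear statistic at scale $\ell$. Section~\ref{sec:prelim} bounds such a statistic by $\ell^{d-2}$. The squares of the increments therefore add up to
\[
\sum_\ell(R/\ell)^{d-1}\ell^{2d-4}=S\sum_\ell\ell^{d-3},
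\]
which is of order $S$ for $d\le3$. This count has to be carried out at the level of exponential moments, with no information on the correlations between increments. To do so, we compare the full sum with a sparse random subsum taken with larger coefficients. For that subsum the triangle inequality is already sharp enough.

\subsubsection*{Policy on constants}
The letters $c,C$ denote positive constants whose values may vary. They may depend on $d,\beta,\kappa,\delta,\chi$ and on the given domain ($\Omega_0$ in Section~\ref{sec:UBmod}). They never depend on $N,z,R,Q,T$, or on the function $h$ below. We assume that $R$ and $N$ are large. Since $\kappa$ is arbitrary, we freely use our estimates with $\kappa/2$ or $\kappa/4$ in its place.

\section{Preliminaries}\label{sec:prelim}
We use the following notation.
\begin{itemize}
\item $\avg_Bu$ is the mean of $u$ over $B$, and $\wt u(x)=\avg_{B(x,1)}u$. Measures are smoothed in the same way.
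\item $\nu(f)=\int f\,d\nu$, and $\|f\|_*=\int\sup_{B(x,1)}|\Delta f|\,dx$.
\item A function $h\in C_c^2(\Sigma)$ is \emph{admissible} if $|\Delta h|\le c_d\beta/2$. Then $\bP_h$ is the probability measure proportional to $e^{\nu(h)}\bP$, and $\rho_h$ is the intensity of $\mu$ under $\bP_h$.
\item $b=b_h=\one_\Sigma-\Delta h/(c_d\beta)$ is the background. We have $\int b=N$, and $\frac12\le b\le\frac32$ on $\Sigma$.
\item $\Phi=g*(\mu-b)$ is the electric potential.
\end{itemize}

\subsection{Basic facts from~\cite{Thoma}}
Let $r_N$ be the radius of $\Sigma$. Up to an additive constant, $V=-g*\one_\Sigma+\zeta$. Here $\zeta\ge0$ is radial and subharmonic, vanishes on $\Sigma$, and satisfies $\zeta(x)\ge c|x|^2$ for $|x|\ge2r_N$.

Fix an admissible $h$. Under $\bP_h$ the external potential is $V-h/\beta=-g*b+\zeta+\text{const}$. So the conditional density of $x_i$ given the other particles is proportional to $e^{-\beta W_i}$, where
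\[
W_i=\sum_{j\ne i}g(\cdot-x_j)-g*b+\zeta=\Phi-g(\cdot-x_i)+\zeta .
\]
Since $g$ is superharmonic, $\Delta W_i\le\frac32c_d$, and therefore
\begin{equation}\label{eq:mean}
\avg_{B(x,r)}W_i\le W_i(x)+Cr^2 .
\end{equation}
Write $\hat x_i=(x_j)_{j\ne i}$. Multiplying the joint density by $e^{\beta(W_i(x_i)-W_i(y))}$ replaces $x_i$ by $y$ in it. Hence, for all $F\ge0$,
\begin{equation}\label{eq:swap}
\bE_h\sum_i\int F(x_i,y,\hat x_i)\,e^{\beta(W_i(x_i)-W_i(y))}\,dy=\bE_h\sum_i\int F(x,x_i,\hat x_i)\,dx .
\end{equation}
The next lemma is due to Thoma~\cite{Thoma}. We include a short proof.

\begin{lemma}\label{lem:over}
We have $\rho_h\le C$. Moreover, for $z\in\bR^d$, $r\ge1$ and $Q\ge Cr^d$,
\[
\bP_h\big[\mu(B(z,r))\ge Q\big]\le\exp(-cQ^2r^{2-d}).
\]
\end{lemma}
\begin{proof}
Let $n_z=\mu(B(z,r))$, let $\la\ge0$, and put $m=\sup_z\bE_h[n_ze^{\la n_z}]<\infty$. If $|x_i-x_j|\le2r$, then $g(x_i-x_j)$ exceeds the mean of $g(\cdot-x_j)$ over $B(x_i,3r)$ by at least $cr^{2-d}$. So, for $x_i\in B(z,r)$,
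\[
W_i(x_i)-\avg_{B(x_i,3r)}W_i\ge cr^{2-d}(n_z-1)-Cr^2 .
\]
Apply~\eqref{eq:swap} with $F=\one_{B(z,r)}(x)\one_{B(x,3r)}(y)|B(0,3r)|^{-1}e^{\la n'}$, where $n'$ counts the points of $\hat x_i$ in $B(z,r)$. By Jensen's inequality,
\[
\bE_h\Big[n_ze^{\la n_z}\,e^{-\la+\beta(cr^{2-d}(n_z-1)-Cr^2)}\Big]\le\bE_h\big[\mu(B(z,4r))e^{\la n_z}\big]\le C_1m .
\]
For the last step, cover $B(z,4r)$ by boundedly many balls of radius $r$ and use $se^{\la t}\le se^{\la s}+te^{\la t}$.

The last factor on the left is at least $2C_1$ once $n_z\ge n_0:=C_2(\la+r^2)r^{d-2}$. Thus $m\le n_0e^{\la n_0}+m/2$, that is, $m\le2n_0e^{\la n_0}$. If $Q\ge4C_2r^d$, take $\la=Qr^{2-d}/(4C_2)$. Then $n_0\le Q/2$, and Markov's inequality gives $\bP_h[n_z\ge Q]\le e^{-\la Q/2}$.

The choice $\la=0$, $r=1$ gives $\wt\rho_h\le C$. By~\eqref{eq:mean} and Jensen's inequality, $e^{-\beta W_i(x)}\le C\avg_{B(x,1)}e^{-\beta W_i}$. Integrating over the other particles gives $\rho_h\le C\wt\rho_h\le C$.
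\end{proof}

\subsection{The electric potential}
We first show that a high value of the potential forces some particle to sit at a high potential. Put
\[
A_i=\avg_{B(x_i,2)}\big(W_i(x_i)-W_i\big)_+ .
\]

\begin{lemma}\label{lem:maxp}
For every configuration of distinct points and every $x\in\Sigma_\kappa$ there is $i$ such that
\[
\wt\Phi(x)\le W_i(x_i)+2^dA_i-c|x_i-x|^2+C .
\]
\end{lemma}
\begin{proof}
Let $\sigma=\frac12\one_{B(x,\kappa r_N/2)}$, so that $\sigma\le\wt b$, and let $\psi=(g*\sigma)(x)-g*\sigma$. The function $\psi(y)$ increases with $|y-x|$, and equals $c_d|y-x|^2/(4d)$ on the support of $\sigma$. Using $\psi$ when $|y-x|\le3r_N$ and $\zeta$ otherwise, we get
\begin{equation}\label{eq:barrier}
\psi(y)+\zeta(y)\ge c|y-x|^2,\qquad y\in\bR^d .
\end{equation}

Up to a constant, the continuous function $\wt\Phi-\psi$ is the potential of $\wt\mu-\wt b+\sigma$, which has compact support and positive total mass. This potential tends to $-\infty$ at infinity if $d=2$, and tends to $0$ through positive values if $d=3$. In both cases it attains its supremum. It is subharmonic outside $\bigcup_i\overline{B(x_i,1)}$. By the strong maximum principle, there are a maximizer $y$ and an index $i$ with $|y-x_i|\le1$.

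Since $\psi(x)=0$, we have $\wt\Phi(y)\ge\wt\Phi(x)+\psi(y)$. Also $\wt g\le C$ and $\wt\zeta\ge\zeta$, so~\eqref{eq:barrier} gives
\[
\wt W_i(y)\ge\wt\Phi(x)+c|x_i-x|^2-C .
\]
On the other hand, \eqref{eq:mean} gives $\avg_{B(x_i,2)}(W_i-W_i(x_i))_+\le A_i+C$. As $B(y,1)\subset B(x_i,2)$, it follows that $\wt W_i(y)\le W_i(x_i)+2^d(A_i+C)$.
\end{proof}

By~\eqref{eq:swap}, a particle rarely sits at a potential much higher than one to which it could move. This gives the following bound.

\begin{proposition}\label{prop:pot}
For every admissible $h$ and all $x,y\in\Sigma_\kappa$,
\[
\bE_h\avg_{B(x,1)}\big|\Phi-\wt\Phi(y)\big|\le C\log(2+|x-y|).
\]
\end{proposition}
\begin{proof}
Put $A_i'=\avg_{B(y,1)}(W_i(x_i)-W_i)_+$. Since $\zeta=0$ on $B(y,1)$, for every $i$ we have
\[
W_i(x_i)-A_i'\le\wt W_i(y)=\wt\Phi(y)-\wt g(y-x_i)\le\wt\Phi(y)+\log(1+|x-y|)+|x_i-x| .
\]
Together with Lemma~\ref{lem:maxp}, this gives a constant $a>0$ such that
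\[
\wt\Phi(x)-\wt\Phi(y)\le C+\log(1+|x-y|)+2^d\max_i\big(A_i-a|x_i-x|^2\big)+\max_i\big(A_i'-a|x_i-x|^2\big).
\]
We bound each maximum using $\max_it_i\le\beta^{-1}\sum_ie^{\beta t_i}$. By Jensen's inequality,
\[
e^{\beta A_i}\le1+\avg_{B(x_i,2)}e^{\beta(W_i(x_i)-W_i)} .
\]
So~\eqref{eq:swap} and Lemma~\ref{lem:over} give
\[
\bE_h\sum_ie^{\beta(A_i-a|x_i-x|^2)}\le2\|\rho_h\|_\infty\int e^{-\beta a|u|^2}du\le C .
\]
The same holds for $A_i'$. Hence $\bE_h(\wt\Phi(x)-\wt\Phi(y))_+\le C\log(2+|x-y|)$, and exchanging $x$ and $y$ bounds the absolute value.

Finally, $\Phi-\wt\Phi=(g-\wt g)*(\mu-b)$, and $g-\wt g$ is integrable and supported in the unit ball. So $\bE_h|\Phi-\wt\Phi|\le C$ at every point. The proposition follows by averaging over $B(x,1)$.
\end{proof}

\begin{corollary}\label{cor:lin}
Let $f\in C_c^2$ be supported in a ball $B(z,L)\subset\Sigma_\kappa$ with $L\ge2$. For every admissible $h$,
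\begin{equation}\label{eq:L1}
\bE_h\Big|\int f\,d(\mu-b_h)\Big|\le C\|f\|_*\log L .
\end{equation}
If $f$ is itself admissible, then
\begin{equation}\label{eq:laplace}
\Big|\log\bE e^{\nu(f)}-\frac{\|\nabla f\|_2^2}{2c_d\beta}\Big|\le C\|f\|_*\log L .
\end{equation}
\end{corollary}
\begin{proof}
We have $\int f\,d(\mu-b)=-c_d^{-1}\int\Delta f\,(\Phi-\wt\Phi(z))$. The absolute value of the last integral is at most
\[
\int\Big(\sup_{B(x,1)}|\Delta f|\Big)\avg_{B(x,1)}\big|\Phi-\wt\Phi(z)\big|\,dx,
\]
so~\eqref{eq:L1} follows from Proposition~\ref{prop:pot}. Next,
\[
\frac d{dt}\log\bE e^{t\nu(f)}=\bE_{tf}\,\nu(f)=\frac{t\|\nabla f\|_2^2}{c_d\beta}+\bE_{tf}\int f\,d(\mu-b_{tf}).
\]
Integrating over $t\in[0,1]$ and using~\eqref{eq:L1} gives~\eqref{eq:laplace}.
\end{proof}

\subsection{A few geometric facts}
\begin{claim}\label{claim:geo}
Let $\Omega$ be a domain, $U=z+R\Omega$ and $0<w\le R/2$.
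\begin{enumerate}
\item[(i)] The $w$-neighborhood of $\partial U$ has volume at most $CwS$.
\item[(ii)] A maximal $w$-separated subset of $\partial U$ has between $cS/w^{d-1}$ and $CS/w^{d-1}$ points. At most $C(t/w)^{d-1}$ of them lie in any ball of radius $t\ge w$.
\item[(iii)] For $y\in\partial U$ with inner normal $n$, the indicator of $(U-y)/w$ approaches that of $\{x\cdot n>0\}$ in $L^1_{\rm loc}$ as $w/R\to0$, uniformly in $y$.
\item[(iv)] If $w\ge1$, there are $f_\pm\in C_c^\infty(B(z,3R))$ with $0\le f_-\le\one_U\le f_+\le1$ and
\[
\int(f_+-f_-)\le CwS,\qquad|\Delta f_\pm|\le Cw^{-2},\qquad\|\nabla f_\pm\|_2^2+\|f_\pm\|_*\le CS/w .
\]
\end{enumerate}
\end{claim}
\begin{proof}
The boundary of $\Omega$ is covered by finitely many graphs with uniformly continuous gradients, and this gives (i)--(iii). For (iv), mollify the indicators of $\{\dist(\cdot,U)<w/2\}$ and $\{\dist(\cdot,U^c)>w/2\}$ at scale $w/4$, and use (i).
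\end{proof}

\section{Upper bound for \texorpdfstring{$d-1<\alpha<d$}{d-1 < alpha < d}}\label{sec:UBlarge}
\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:every}(b)]
Let $w=\eps Q/S$, where $\eps$ is a small constant, and take $f_\pm$ from Claim~\ref{claim:geo}(iv). Note that $w^2\ge\log R$ for large $R$. If $\nu(U)\ge Q$, then $\nu(f_+)\ge Q-CwS\ge Q/2$.

The function $\theta w^2f_+$ is admissible for some $\theta\in(0,1)$ independent of $\eps$. By Markov's inequality and~\eqref{eq:laplace},
\[
\log\bP[\nu(U)\ge Q]\le-\tfrac12\theta w^2Q+C\theta^2w^3S+C\theta wS\log R\le-\theta w^2Q\big(\tfrac12-C\eps\big).
\]
For small $\eps$ this is at most $-cQ^3/S^2$. The left tail is bounded in the same way, using $-\theta w^2f_-$.
\end{proof}

\section{Upper bound for \texorpdfstring{$\frac{d-1}2<\alpha<d-1$}{(d-1)/2 < alpha < d-1}}\label{sec:UBmod}
The following proposition applies to an arbitrary point process.

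\begin{proposition}\label{prop:transfer}
Let $d\in\{2,3\}$, let $\Omega_0\subset B(0,1)$ be a domain, and let $R\ge R_0$, $z\in\bR^d$ and $M\ge1$. Let $\mu$ be a point process independent of $T$, and suppose that $\nu=\mu-{\tt Leb}$ satisfies
\begin{equation}\label{eq:H}
\log\bE e^{\nu(f)}\le M\|f\|_*\quad\text{for all $f\in C_c^2(B(z,3R))$ with $|f|\le1$ and $|\Delta f|\le1/M$.}
\end{equation}
Let $\Gamma$ be a Borel set that agrees with $\Omega_0$ outside the $1/R$-neighborhood of $\partial\Omega_0$. Then
\[
\log\ET\,\bE\exp\Big(\la\,\nu\big(z+RT^{-1}(\Gamma)\big)\Big)\le1+C\la^2M^2S\log^9R\qquad\text{for }|\la|\le\frac c{M\log^4R}.
\]
The constants $c,C,R_0$ depend only on $d,\delta,\chi$ and $\Omega_0$.
\end{proposition}

The Coulomb gas satisfies~\eqref{eq:H} with $M=C\log R$ whenever $B(z,3R)\subset\Sigma_\kappa$. This follows from~\eqref{eq:laplace}, because $\|\nabla f\|_2^2=-\int f\Delta f\le\|f\|_*$ when $|f|\le1$. By Fatou's lemma, every bulk limit satisfies~\eqref{eq:H} with $M=C\log R$ too. The lattice $\bZ^d$ satisfies it with $M=C$, since the periodic Green function is locally integrable.

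In the proof of the proposition we may take $z=0$.

\subsection{The unrevealed scales smooth the boundary}
Let $T_k$ be the map~\eqref{eq:T} with the sum stopped at level $k$, so that $T_0$ is the identity. For small $\delta$, the maps $T_k$, $T$ and their inverses are $2$-Lipschitz, and
\begin{equation}\label{eq:Tk}
|T-T_k|\le2\sqrt d\,a_{k+1}\le2^{-k-1},\qquad|\nabla^2T_k|\le C2^k .
\end{equation}

\begin{lemma}\label{lem:smooth}
For every Borel set $\Gamma$ and every $k\ge0$, the function
\[
x\longmapsto\PT\big[T(x)\in\Gamma\mid\xi_{m,j}:\ m\le k,\ j\in\bZ^d\big]
\]
is $C^2$, and its second derivatives are bounded by $C(k+1)^44^k$.
\end{lemma}
\begin{proof}
For each $x$ and $m$ there is $j$ with $\chi(2^mx-j)=1$. Hence $\Theta_m(x)$ is uniform modulo $2\pi\bZ^d$. So the law of $T(x)-T_k(x)$ \emph{does not depend on $x$}. It is the law of $Z_k=\sum_{m>k}a_m\sin\omega_m$, where the $\omega_m$ are independent and uniform on $[0,2\pi]^d$. The function in the lemma is therefore $u_k\circ T_k$, where $u_k(y)=\PT[y+Z_k\in\Gamma]$.

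The characteristic function of $Z_k$ is $\prod_{i=1}^d\prod_{m>k}J_0(a_mt_i)$, where the Bessel function $J_0$ satisfies $|J_0(t)|\le\min(1,C|t|^{-1/2})$. We have $a_m\ge ca_{k+1}$ for $k<m\le k+8$. Keeping only these eight values of $m$, we bound the characteristic function by
\[
C\prod_{i=1}^d(1+a_{k+1}|t_i|)^{-4}.
\]
By Fourier inversion, $Z_k$ has a $C^2$ density whose derivatives of order $s\le2$ are bounded by $Ca_{k+1}^{-d-s}$. This density is supported in a ball of radius $Ca_{k+1}$, so $|\nabla^su_k|\le Ca_{k+1}^{-s}$. The chain rule and~\eqref{eq:Tk} finish the proof.
\end{proof}

\subsection{The martingale}
Let $\ell_k=2^{-k}R$ for $k\le K$, where $K$ is defined by $1\le\ell_K<2$. Put $\ell_{K+1}=\ell_K$. We reveal the variables $\xi$ in steps $\iota=(k,j)$, where $1\le k\le K+1$ and $j\in\bZ^d$.
\begin{itemize}
\item If $k\le K$, the step reveals $\xi_{k,j}$. We put $I_\iota=2^{-k}(j+[-1,2]^d)$.
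\item If $k=K+1$, the step reveals all $\xi_{m,j'}$ with $m>K$ and $2^{-m}j'\in2^{-K}(j+[0,1)^d)$. We put $I_\iota=2^{-K}(j+[-1,2]^d)$.
\end{itemize}
In both cases, the variables of step $\iota$ affect $T(x)$ only for $x\in I_\iota$. The cubes of a given level $k$ have bounded overlap. By~\eqref{eq:Tk} we always have $T^{-1}(\Gamma)\subset B(0,2)$. So the steps whose cubes miss $B(0,2)$ do not affect $T^{-1}(\Gamma)$, and we discard them. We order the finitely many remaining steps by increasing level, and arbitrarily within each level.

Let $U=RT^{-1}(\Gamma)$ and $F_0(x)=\PT[x\in U]$. Let $H_\iota(x)$ be the change at step $\iota$ of the conditional probability that $x\in U$. Then
\begin{equation}\label{eq:mart}
\one_U=F_0+\sum_\iota H_\iota .
\end{equation}
The function $H_\iota$ is bounded by $1$ and supported in $RI_\iota\cap\overline{B(0,2R)}$. For each $x$, the variable $H_\iota(x)$ has mean zero given the earlier steps. Given the earlier steps, we call $\iota$ \emph{inactive} if $H_\iota\equiv0$ for all values of the variables revealed at step $\iota$, and \emph{active} otherwise.

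\begin{lemma}\label{lem:incr}
The following hold for all values of the variables $\xi$.
\begin{enumerate}
\item[(i)] There are at most $CS/\ell_k^{d-1}$ active steps of level $k$.
\item[(ii)] We have $|\Delta F_0|\le CR^{-2}$ and $\|F_0\|_*\le CR^{d-2}$. If $\iota$ has level $k\le K$, then $H_\iota\in C^2$ and
\[
|\Delta H_\iota|\le C\ell_k^{-2}\log^4R,\qquad\|H_\iota\|_*\le C\ell_k^{d-2}\log^4R .
\]
\item[(iii)] If $\iota$ has level $K+1$, then $|\nu(H_\iota)|\le\nu(G_\iota)+C$. Here $G_\iota$ is a deterministic smooth function, supported within distance $1$ of $RI_\iota$, with $0\le G_\iota\le1$ and $|\Delta G_\iota|\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $|T-T_{k-1}|\le2^{-k}$ and $1/R\le2^{1-k}$. Suppose that $\dist(T_{k-1}(x),\partial\Omega_0)>3\cdot2^{-k}$. Then the closed ball of radius $2^{-k}$ around $T_{k-1}(x)$ lies in $\Gamma$ or in its complement, so the event $\{T(x)\in\Gamma\}$ is decided by the levels below $k$. Hence the cube of an active step of level $k$ is mapped by $T_{k-1}$ into the $C2^{-k}$-neighborhood of $\partial\Omega_0$. The preimage of this neighborhood has volume at most $C2^{-k}$. By bounded overlap, it contains at most $C2^{k(d-1)}$ of the cubes.

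(ii) The conditional probabilities just before and just after a step of level $k\le K$ are averages of the function in Lemma~\ref{lem:smooth}, evaluated at $x/R$. Since $K\le C\log R$, this bounds $\Delta H_\iota$. The bound on $\|H_\iota\|_*$ follows, because $RI_\iota$ has side $3\ell_k\ge3$. For $F_0$, use Lemma~\ref{lem:smooth} with $k=0$.

(iii) Take $G_\iota$ equal to $1$ on $RI_\iota$, a cube of side at most $6$. Then $|H_\iota|\le G_\iota$, and
\[
|\nu(H_\iota)|\le\int G_\iota\,d\mu+\int G_\iota\,dx=\nu(G_\iota)+2\int G_\iota\,dx.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transfer}}
The proof has three steps. The first is a standard decoupling argument (see~\cite{PG}), and the second is in the spirit of Maurey's empirical method~\cite{Pisier}. Let $\theta$ be a small constant, and put
\[
\tau=2\la,\qquad s=\frac\theta{M\log^4R},\qquad s_k=s\,\ell_k^{2-d},\qquad t_k=\max(s_k,2|\tau|),\qquad p_k=\frac{2\tau^2}{t_k^2}\le\frac12 .
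\]
We assume that $|\la|\le s/4$, so that $t_k\le s$ for all $k$.

\smallskip
\emph{Step 1: decoupling.}
Let $m_\iota$ be the mean of $e^{\tau\nu(H_\iota)}$ over the variables revealed at step $\iota$, with $\mu$ and the earlier steps held fixed. For every fixed $\mu$, the product $\prod_\iota(e^{\tau\nu(H_\iota)}/m_\iota)$ has $\ET$-mean one. By~\eqref{eq:mart} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\big(\ET\,\bE e^{\la\nu(U)}\big)^2\le\ET\,\bE\Big[e^{\tau\nu(F_0)}\prod_\iota m_\iota\Big].
\end{equation}
We now fix all the variables $\xi$ and bound the inner expectation uniformly in them. Inactive steps have $m_\iota=1$, so from here on $\iota$ runs over the active steps. We write $k$ for the level of $\iota$.

\smallskip
\emph{Step 2: passing to a sparse sum.}
We have $e^x-1-x\le2(\cosh x-1)$, and $(\cosh x-1)/x^2$ increases with $|x|$. Hence every bounded random variable $X$ of mean zero satisfies
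\begin{equation}\label{eq:sparse}
\mathrm E\,e^{\tau X}\le1+2\,\mathrm E\,[\cosh(\tau X)-1]\le1-p_k+p_k\,\mathrm E\cosh(t_kX).
\end{equation}
Let $H_\iota'$ be the function $H_\iota$ with the variables of step $\iota$ resampled and the earlier steps unchanged. Let $\eta_\iota$ equal $\pm1$ with probability $p_k/2$ each, and $0$ otherwise. All these new variables are independent of each other and of $\mu$, and we denote their expectation by $\ET'$. By~\eqref{eq:sparse} and Lemma~\ref{lem:incr}(iii),
\[
m_\iota\le\ET'e^{t_k\eta_\iota\nu(H_\iota')}\quad(k\le K),\qquad m_\iota\le\ET'e^{t_k|\eta_\iota|(\nu(G_\iota)+C)}\quad(k=K+1).
\]
Multiplying these bounds gives
\begin{equation}\label{eq:product}
e^{\tau\nu(F_0)}\prod_\iota m_\iota\le\ET'\exp\Big(\nu(f)+C\sum_{\iota:\,k=K+1}t_k|\eta_\iota|\Big),
\end{equation}
where
\[
f=\tau F_0+\sum_{\iota:\,k\le K}t_k\eta_\iota H_\iota'+\sum_{\iota:\,k=K+1}t_k|\eta_\iota|G_\iota .
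\]

\smallskip
\emph{Step 3: averaging over the particles.}
The function $f\in C_c^2(B(0,3R))$ does not depend on $\mu$. By bounded overlap and Lemma~\ref{lem:incr}, for small $\theta$ we have
\[
|f|\le C(K+1)s\le1,\qquad|\Delta f|\le Cs\log^4R\sum_k\ell_k^{-2}\le\frac1M .
\]
So~\eqref{eq:H} applies to $f$. For small $\theta$ we also have
\[
M\|H_\iota'\|_*\le\frac1{s_k}\quad(k\le K),\qquad M\|G_\iota\|_*+C\le\frac1{s_k}\quad(k=K+1).
\]
Take $\bE$ in~\eqref{eq:product} and use the triangle inequality for $\|\cdot\|_*$. This gives
\[
\bE\Big[e^{\tau\nu(F_0)}\prod_\iota m_\iota\Big]\le e^{CM|\tau|R^{d-2}}\prod_\iota\big(1-p_k+p_ke^{t_k/s_k}\big).
\]

Each factor of the last product is at most $\exp(4\tau^2/s_k^2)$. Indeed, if $t_k=s_k$, it is at most $1+2p_k$. Otherwise $t_k/s_k=2|\tau|/s_k>1$, and it is at most $e^{t_k/s_k}\le e^{(t_k/s_k)^2}$. By Lemma~\ref{lem:incr}(i), and since $d\le3$,
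\[
\sum_\iota\frac{4\tau^2}{s_k^2}\le\frac{C\tau^2S}{s^2}\sum_{k=1}^{K+1}\ell_k^{d-3}\le C\tau^2M^2S\log^9R .
\]
Finally, $CM|\tau|R^{d-2}\le1+C\tau^2M^2R^{2d-4}$ and $R^{2d-4}\le S$. Inserting these bounds into~\eqref{eq:CS} proves the proposition.\qed

\subsection{Proof of Theorem~\ref{thm:gauss} and Corollary~\ref{cor:max}}
Apply Proposition~\ref{prop:transfer} with $M=C\log R$ and $\la=\pm cQ/(S\log^{11}R)$, which is allowed for $Q\le S$. For every $\Gamma$ as in the proposition, Markov's inequality gives
\begin{equation}\label{eq:annealed}
\ET\,\bP\Big[\big|\nu\big(z+RT^{-1}(\Gamma)\big)\big|\ge Q\Big]\le6\exp\Big(-\frac{c_1Q^2}{S\log^{11}R}\Big),\qquad0\le Q\le S .
\end{equation}
The case $\Gamma=\Omega_0$ is part (i).

To treat all windows at once we use a net. It consists of the pairs $(z',R')$ with $R'\in[2^m,2^{m+1})\cap8^{-m}\bZ$ and $z'\in8^{-m}\bZ^d$, for all large integers $m$. To each pair we attach $S'=(R')^{d-1}$ and the sets $U^\pm=z'+R'T^{-1}(\Gamma^\pm)$, where
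\[
\Gamma^+=\{\dist(\cdot,\Omega_0)<(R')^{-3}\},\qquad\Gamma^-=\{\dist(\cdot,\Omega_0^c)>(R')^{-3}\}.
\]
Every window~\eqref{eq:window} has a pair in the net with $|z-z'|+|R-R'|\le CR^{-3}$ and $B(z',3R')\subset\Sigma_{\kappa/2}$. For $x\in B(z,3R)$, the points $T((x-z)/R)$ and $T((x-z')/R')$ differ by at most $CR^{-4}$. Hence $U^-\subset U\subset U^+$. Also $|U^+\setminus U^-|\le CR^{d-3}\le C$. So, for every configuration,
\begin{equation}\label{eq:sandwich}
|\nu(U)|\le\max_\pm|\nu(U^\pm)|+C .
\end{equation}

Consider the function of $T$ given by
\[
Y=\sum_NN^{-C_1}\sum_{(z',R'),\,\pm}\ \sum_{0\le q\le S'}\exp\Big(\frac{c_1q^2}{S'\log^{11}R'}\Big)\,\bP\big[|\nu(U^\pm)|\ge q\big].
\]
Here $q$ is an integer, and the pairs are those with $B(z',3R')\subset\Sigma_{\kappa/2}$. For each $N$ there are at most $N^C$ terms. By~\eqref{eq:annealed}, $\ET Y<\infty$ if $C_1$ is large, so $Y<\infty$ for almost every $T$.

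Each term of the sum is at most $Y$. Together with~\eqref{eq:sandwich} and the choice $q=\lfloor Q/2\rfloor$, this proves (ii) for $Q\ge C$. For bounded $Q$ there is nothing to prove. Part (iii) is proved in the same way, with $z'=0$ and with the weights $(R')^{-C_1}$ in place of the sum over $N$.

For Corollary~\ref{cor:max}, take $q=\lfloor\frac12\sqrt{S'}\log^7N\rfloor$, which is at most $S'$ in the stated range. If $Y<\infty$, each event $\{|\nu(U^\pm)|\ge q\}$ has probability at most $YN^{C_1}e^{-c\log^3N}$. A union bound over the net and~\eqref{eq:sandwich} finish the proof.\qed

\section{Lower bound for \texorpdfstring{$d-1<\alpha<d$}{d-1 < alpha < d}}\label{sec:LBlarge}
We tilt the gas so that it forms a double layer along $\partial U$, as in the physical picture of~\cite{JLM}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:every}(b)]
Let $\vartheta(x)=\exp(-1/(1-|x|^2))$ in the unit ball, and $\vartheta=0$ outside it. By the divergence theorem, $-\int_{\{x\cdot n>-1/2\}}\Delta\vartheta$ is a positive number that does not depend on the unit vector $n$.

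Put $w=C_1Q/S$, with $C_1$ to be chosen. Let $(y_j)$ be a maximal $4w$-separated subset of $\partial U$, with inner normals $n_j$, and set
\[
h(x)=\theta w^2\sum_j\vartheta\Big(\frac{x-y_j}w-\frac{n_j}2\Big).
\]
The summands have disjoint supports, so $h$ is admissible for a small constant $\theta$. If $w/R$ is small, Claim~\ref{claim:geo}(ii) and (iii) give
\[
\int_U(b_h-1)\ge cwS,\qquad\|\nabla h\|_2^2\le Cw^3S,\qquad\|h\|_*\le CwS,
\]
with constants independent of $C_1$. Choose $C_1\ge1$ so that $\int_U(b_h-1)\ge3Q$. The assumption $Q\le cR^d$, with $c$ small, then makes $w/R$ small.

Take $f_-$ from Claim~\ref{claim:geo}(iv) with width $\eps Q/S$. For small $\eps$ we have $\int f_-b_h\ge|U|+2Q$, and hence
\[
\nu(U)\ge2Q+\int f_-\,d(\mu-b_h).
\]
By~\eqref{eq:L1}, the last integral has $\bP_h$-mean absolute value at most $CS^2Q^{-1}\log R\le CQ/\log R$. So $\bP_h[\nu(U)\ge Q]\ge\frac34$. Since $w^2\ge\log R$, the bound~\eqref{eq:L1} also gives
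\[
\bE_h|\nu(h)|\le\frac{\|\nabla h\|_2^2}{c_d\beta}+C\|h\|_*\log R\le Cw^3S .
\]
Thus the event $\mathcal E=\{\nu(U)\ge Q,\ \nu(h)\le C_2w^3S\}$ has $\bP_h[\mathcal E]\ge\frac12$ if $C_2$ is large. By~\eqref{eq:laplace},
\[
\bP[\mathcal E]=\bE e^{\nu(h)}\cdot\bE_h\big[e^{-\nu(h)}\one_{\mathcal E}\big]\ge\tfrac12\exp\big(-CwS\log R-C_2w^3S\big)\ge\exp(-CQ^3/S^2).\qedhere
\]
\end{proof}

\section{Lower bound for \texorpdfstring{$\frac{d-1}2<\alpha<d-1$}{(d-1)/2 < alpha < d-1}}\label{sec:LBmod}
As in~\cite{NY}, we reduce to a sum of independent bounded variables. In the Euclidean gas the independence has to be created, and we use the random-cluster device of~\cite{ES} for this. The following standard estimate is proved in Appendix~\ref{sec:app}.

\begin{claim}\label{claim:md}
Let $Y$ be a finite sum of independent variables of mean zero, each bounded by $1$ in absolute value, and let $\sigma^2>0$ be its variance. If $\sigma\le Q\le\sigma^2/32$, then $\bP[Y\ge Q]\ge\frac14\exp(-2^{10}Q^2/\sigma^2)$.
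\end{claim}

\subsection{Independent particles near the boundary}
In this section $h=0$. Apply~\eqref{eq:L1} to a non-negative bump function at scale $r$. It shows that a ball of radius $r$ in the bulk is empty with probability at most $Cr^{-2}\log r$. Fix $r\ge2$ so that this is at most $\frac1{10}$.

Let $D\ge10r$ be a large constant, let $y_1,\dots,y_m$ be a maximal $D$-separated subset of $\partial U$, and put $B_j=B(y_j,r)$. For large $R$, both $B_j\cap U$ and $B_j\setminus U$ have volume at least $|B_j|/3$. For $j\ne k$, $x\in B(y_j,r+1)$ and $x'\in B(y_k,r+1)$, set
\[
\gamma_{jk}(x,x')=g(x-x')-g(x-y_k)-g(y_j-x')+g(y_j-y_k).
\]
Then $|\gamma_{jk}|\le\eps_{jk}:=Cr^2|y_j-y_k|^{-d}$. By Claim~\ref{claim:geo}(ii), $\sum_{k\ne j}\eps_{jk}\le Cr^2D^{-d}$. We fix $D$ so that
\begin{equation}\label{eq:D}
\sum_{k\ne j}\eps_{jk}\le\frac1{20\beta}\quad\text{for all }j,\qquad cS\le m\le S .
\end{equation}

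Let $J$ be the set of indices of the non-empty balls. For $j\in J$, mark the particle of smallest label in $B_j$ and call its position $X_j$. Condition on which ball, if any, contains each label, and on the positions of the unmarked particles. The density of $(X_j)_{j\in J}$ on $\prod_{j\in J}B_j$ is then proportional to
\[
\prod_{j\in J}e^{-\beta V_j(X_j)}\prod_{j<k\text{ in }J}(1+q_{jk}),\qquad q_{jk}=e^{\beta(\eps_{jk}-\gamma_{jk}(X_j,X_k))}-1\ge0,
\]
where
\[
V_j=V+\sum_{x_i\text{ unmarked}}g(\cdot-x_i)+\sum_{k\in J\setminus\{j\}}g(\cdot-y_k).
\]
Given the configuration, \emph{link} each pair $j<k$ in $J$ independently with probability $q_{jk}/(1+q_{jk})\le2\beta\eps_{jk}$. The joint weight of the positions and the links is
\[
\prod_{j\in J}e^{-\beta V_j(X_j)}\prod_{j<k\text{ linked}}q_{jk}.
\]

Call $j\in J$ \emph{free} if it has no links. Let $\mathcal F$ be the sigma-algebra generated by the conditioning above, the links, and the positions $X_j$ of the indices that are not free. Given $\mathcal F$, the free $X_j$ are independent, with densities proportional to $e^{-\beta V_j}$ on $B_j$. Put
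\[
\pi_j=\bP[X_j\in U\mid\mathcal F],\qquad\sigma^2=\sum_{j\text{ free}}\pi_j(1-\pi_j).
\]

\begin{lemma}\label{lem:var}
We have $\bP[\sigma^2\ge cS]\ge\frac25$.
\end{lemma}
\begin{proof}
Call $j$ \emph{good} if it is free and $\int_{B(y_j,r+1)}|\Phi-\wt\Phi(y_j)|\le C_1$. By Proposition~\ref{prop:pot}, the last condition fails with probability at most $\frac1{10}$ if $C_1$ is large. By~\eqref{eq:D}, the index $j$ has a link with probability at most $\frac1{10}$. So each $j\le m$ is good with probability at least $\frac7{10}$. By Markov's inequality, there are at least $m/2$ good indices with probability at least $\frac25$.

It remains to show that $c\le\pi_j\le1-c$ for good $j$. On $B(y_j,r+1)$,
\[
V_j=\Phi-g(\cdot-X_j)-\sum_{k\in J\setminus\{j\}}\gamma_{jk}(\cdot,X_k)+\text{const}.
\]
So there is a number $a$ with $\int_{B(y_j,r+1)}|V_j-a|\le C$. Since $\Delta V_j\le c_d$, the mean value inequality gives $V_j\ge a-C$ on $B_j$. Hence $\int_{B_j}e^{-\beta(V_j-a)}\le C$. By Jensen's inequality, the integrals of $e^{-\beta(V_j-a)}$ over $B_j\cap U$ and over $B_j\setminus U$ are both at least $c$.
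\end{proof}

\subsection{Proof of Theorem~\ref{thm:every}(a)}
We can write $\nu(U)=Y_0+Y$, where $Y_0$ is $\mathcal F$-measurable and
\[
Y=\sum_{j\text{ free}}\big(\one_U(X_j)-\pi_j\big).
\]
Let $\sqrt S\le Q\le cS$ with $c$ small. On the event of Lemma~\ref{lem:var} we have $\sigma\le Q\le\sigma^2/32$. Apply Claim~\ref{claim:md} conditionally on $\mathcal F$, to $Y$ if $Y_0\ge0$ and to $-Y$ otherwise. This gives
\[
\bP\big[|\nu(U)|\ge Q\big]\ge\tfrac1{10}\exp(-CQ^2/S).
\]
Since $Q^2\ge S$, the factor $\frac1{10}$ can be absorbed into $C$.\qed

\section{Overcrowding probabilities}\label{sec:over}
\subsection{Proof of Theorem~\ref{thm:every}(c)}
Here $Q>|U|$, so $|\nu(U)|\ge Q$ implies $\mu(B(z,2R))\ge Q$. The upper bound is therefore contained in Lemma~\ref{lem:over}.

For the lower bound, choose a ball $B'=B(y,r)\subset U$ with $r=cR$. Let $B=B(y,L)$ have volume $3Q$. The assumption $CR^d\le Q\le cN$ gives $L\ge r$ and $B(y,3L)\subset\Sigma_{\kappa/2}$. Put
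\[
n=\mu(B),\qquad W=V+\sum_{x_i\notin B}g(\cdot-x_i),\qquad\mathcal A=\Big\{2Q\le n\le4Q,\ \inf_BW\ge W(y)-C_1L^2\Big\}.
\]
The event $\mathcal A$ is determined by the particles outside $B$. We claim that $\bP[\mathcal A]\ge\frac12$ if $C_1$ is large. Below we write $g(t)$ for the value of $g$ at distance $t$ from the origin.

Apply Claim~\ref{claim:geo}(iv) to $B$ with width $\sqrt L$. Then~\eqref{eq:L1} gives $\bE|\nu(B)|=o(L^d)$ as $L\to\infty$. By Proposition~\ref{prop:pot}, $\bE\avg_{B(y,2L)}|\Phi-\wt\Phi(y)|\le C\log L$. So, with probability at least $\frac12$, we have $2Q\le n\le4Q$ and the last average is at most $L^2$. Suppose that this is the case. On $\Sigma$,
\[
W=\Phi-\sum_{x_i\in B}\big(g(\cdot-x_i)-g(L)\big)+\text{const},
\]
and each summand has mean absolute value at most $CL^{2-d}$ on $B(y,2L)$. Hence $\avg_{B(y,2L)}|W-a|\le CL^2$ for some number $a$. Since $\Delta W\le c_d$ everywhere, $W(x)\ge\avg_{B(x,L)}W-CL^2\ge a-CL^2$ for $x\in B$. Since $W$ is subharmonic in $B$, $W(y)\le\avg_BW\le a+CL^2$. This proves the claim.

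Given the particles outside $B$, those inside have density proportional to $e^{-\beta\mathcal H}$ on $B^n$, where $\mathcal H=\sum_{i<j}g(x_i-x_j)+\sum_iW(x_i)$. On $\mathcal A$,
\begin{align*}
\inf_{B^n}\mathcal H&\ge\tbinom n2g(2L)+n\big(W(y)-C_1L^2\big),\\
\avg_{(B')^n}\mathcal H&\le\tbinom n2\big(g(r)+Cr^{2-d}\big)+n\big(W(y)+Cr^2\big).
\end{align*}
By Jensen's inequality, the conditional probability that all $n$ particles lie in $B'$ is at least
\[
(r/L)^{dn}\exp\big(-CQ^2R^{2-d}\log Q-CQL^2\big)\ge\exp\big(-CQ^2R^{2-d}\log Q\big).
\]
Here we used $L^2\le CQ^{2/d}\le CQR^{2-d}$. When all $n$ particles lie in $B'$, we have $\nu(U)\ge2Q-|U|\ge Q$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
For every $T$, the set $\Omega=T^{-1}(\Omega_0)$ is a domain, so Theorem~\ref{thm:every} applies to it. Consider first finite $N$, and put $Q=R^\alpha$.

For $\alpha\notin\{d-1,d\}$, Theorem~\ref{thm:every} gives the lower bound, and also the upper bound if $\alpha>d-1$. If $\alpha<d-1$, the upper bound follows from Theorem~\ref{thm:gauss}(ii), because $\log N\le R^{\varphi_d(\alpha)-\eps}$ is negligible compared with $R^{\varphi_d(\alpha)}/\log^{11}R$. The two remaining values of $\alpha$ follow by comparison with nearby values, since the probability is monotone in $\alpha$ and $\varphi_d$ is continuous.

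By Lemma~\ref{lem:over}, a bulk limit has bounded intensity, so almost surely it has no point on $\partial(R\Omega)$. The integer-valued counts $\mu(z_N+R\Omega)$ therefore converge in law along the defining subsequence, and the bounds of Theorem~\ref{thm:every} pass to $\bP_\infty$. We conclude as before, using Theorem~\ref{thm:gauss}(iii).\qed

\appendix
\section{Sums of independent variables: proof of Claim~\ref{claim:md}}\label{sec:app}
Put $\la=16Q/\sigma^2\le\frac12$. For $|x|\le1$ we have $1+x+x^2/4\le e^x\le1+x+x^2$. By independence,
\[
\bE e^{\la Y}\ge e^{\la^2\sigma^2/8},\qquad\bE e^{2\la Y}\le e^{4\la^2\sigma^2}.
\]
By the Paley--Zygmund inequality, the event $\{e^{\la Y}\ge\frac12\bE e^{\la Y}\}$ has probability at least $\frac14e^{-4\la^2\sigma^2}=\frac14e^{-2^{10}Q^2/\sigma^2}$. On this event,
\[
Y\ge\frac{\la\sigma^2}8-\frac{\log2}\la=2Q-\frac{\sigma^2\log2}{16Q}\ge Q,
\]
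since $\sigma\le Q$.\qed

\begin{thebibliography}{BBNY19}
\bibitem[AS21]{AS} S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49 (2021).
\bibitem[BBNY19]{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23 (2019).
\bibitem[BL26]{BL} J. Boursier and T. Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.
\bibitem[Cha19]{Chatterjee} S. Chatterjee. Rigidity of the three-dimensional hierarchical Coulomb gas. \emph{Probab. Theory Related Fields} 175 (2019).
\bibitem[CH25]{CH} A. Cohen and F. Hern\'andez. A simple bound on fluctuations in the 3D Coulomb gas. arXiv:2510.27129.
\bibitem[ES88]{ES} R. G. Edwards and A. D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D} 38 (1988).
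\bibitem[FL22]{FL} M. Fenzl and G. Lambert. Precise deviations for disk counting statistics of invariant determinantal processes. \emph{Int. Math. Res. Not.} (2022).
\bibitem[HSY92]{HSY} B. R. Hunt, T. Sauer and J. A. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem[JLM93]{JLM} B. Jancovici, J. L. Lebowitz and G. Manificat. Large charge fluctuations in classical Coulomb systems. \emph{J. Stat. Phys.} 72 (1993).
\bibitem[Lac26]{LR} R. Lachi\`eze-Rey. From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. arXiv:2606.22940.
\bibitem[LLZ24]{LLZ} G. Lambert, T. Lebl\'e and O. Zeitouni. Law of large numbers for the maximum of the two-dimensional Coulomb gas potential. \emph{Electron. J. Probab.} 29 (2024).
\bibitem[Leb21]{Leble} T. Lebl\'e. The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109.
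\bibitem[LS18]{LS} T. Lebl\'e and S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem[Maj92]{Major} P. Major. Poisson law for the number of lattice points in a random strip with finite area. \emph{Probab. Theory Related Fields} 92 (1992).
\bibitem[MY80]{MY} Ph. A. Martin and T. Yalcin. The charge fluctuations in classical Coulomb systems. \emph{J. Stat. Phys.} 22 (1980).
\bibitem[NSV08]{NSV} F. Nazarov, M. Sodin and A. Volberg. The Jancovici--Lebowitz--Manificat law for large fluctuations of random complex zeroes. \emph{Comm. Math. Phys.} 284 (2008).
\bibitem[NY24]{NY} A. Nishry and O. Yakir. Large charge fluctuations in the hierarchical Coulomb gas. arXiv:2403.03603.
\bibitem[PG99]{PG} V. H. de la Pe\~na and E. Gin\'e. \emph{Decoupling: From Dependence to Independence}. Springer, 1999.
\bibitem[Pis81]{Pisier} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique (1980--1981).
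\bibitem[Ser23]{Serfaty} S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).
\bibitem[Shi06]{Shirai} T. Shirai. Large deviations for the fermion point process associated with the exponential kernel. \emph{J. Stat. Phys.} 123 (2006).
\bibitem[Sin91]{Sinai} Ya. G. Sinai. Poisson distribution in a geometric problem. \emph{Adv. Soviet Math.} 3 (1991).
\bibitem[Tho22]{Thoma} E. Thoma. Overcrowding and separation estimates for the Coulomb gas. arXiv:2210.05902.
\bibitem[Tho25]{Thoma2} E. Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. arXiv:2501.02733.
\end{thebibliography}

\end{document}
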